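\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{Coro}[theoremalph]{Corollary}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Question}{Question}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cF}{\mathcal F}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\PH}{\mathrm{PH}}
\newcommand{\Leb}{\mathrm{Leb}}
\DeclareMathOperator{\supp}{supp}

\title{Hyperbolicity versus Nonhyperbolic Measures:\\
the Conservative Dichotomy on All Three-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

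\begin{abstract}
We prove that a volume-preserving partially hyperbolic $C^{1+\alpha}$-diffeomorphism of a closed three-manifold either is Anosov or has an ergodic measure with zero center Lyapunov exponent. This answers a question of D\'iaz, Yang and Zhang, without the accessibility hypothesis made in that question. In arbitrary dimension, with one-dimensional center, we prove the same dichotomy for diffeomorphisms with quasi-isometric center and for derived from Anosov diffeomorphisms of tori.

The main new tool is a counting argument which excludes unstable laminations with uniformly expanded center. The three-dimensional theorem combines it with the topological classification of Hammerlindl--Potrie and Fenley--Potrie.
\end{abstract}

\section{Introduction}

\subsection{A question and the results}

All ergodic measures of an Anosov diffeomorphism are hyperbolic. This paper concerns the converse:
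\begin{equation}\label{e.question}
\text{If all its ergodic measures are hyperbolic, is a diffeomorphism Anosov?}
\end{equation}
We consider conservative partially hyperbolic diffeomorphisms with one-dimensional center. For them, the center Lyapunov exponent is the only one that can vanish.

D\'iaz, Yang and Zhang \cite{DYZ} answered \eqref{e.question} affirmatively for three families:
\begin{itemize}
\item[(a)] diffeomorphisms of $\TT^3$ homotopic to Anosov;
\item[(b)] perturbations of the time-one map of the geodesic flow of a negatively curved surface;
\item[(c)] accessible, dynamically coherent $C^2$ skew products with circle fibers over a torus.
\end{itemize}
They also treated diffeomorphisms whose two strong foliations are minimal. They asked whether the answer is affirmative for every accessible diffeomorphism of a three-manifold \cite[Question~1]{DYZ}.

Theorem~\ref{t.A} shows that it is, and that accessibility is not needed. Theorems~\ref{t.B} and~\ref{t.C} extend the three families to all dimensions. In (b), the geodesic flow may be replaced by any Anosov flow. In (c), neither accessibility nor any condition on the base is required. We do not settle \eqref{e.question} in dimension at least four outside these classes.

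\subsection{Context}

Without further hypotheses, hyperbolicity of all ergodic measures does not force uniform hyperbolicity, even for partially hyperbolic sets \cite{DHRS}. Nonhyperbolic ergodic measures were constructed by periodic approximation in \cite{GIKN}, and later by means of blenders in \cite{BBD,BDK}. For homoclinic classes the dichotomy holds $C^1$-generically \cite{CCGWY}. Results about \emph{every} map in a class are harder to obtain, since no perturbation is allowed.

The obstacle identified in \cite{DYZ} is a compact invariant set which is saturated by strong unstable leaves and has uniformly expanded center. Avila, Crovisier and Wilkinson \cite{ACW} showed that such a set contains a center-unstable disk if it satisfies their $s$-transversality condition. Crovisier and Potrie \cite{CP} obtain a transversality of this kind after $C^1$-perturbation. For a given map the condition is difficult to verify. In family (a), the paper \cite{DYZ} relies for this on an announced theorem of Avila, Crovisier, Eskin, Potrie, Wilkinson and Zhang. We use neither that theorem nor any transversality hypothesis.

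\subsection{Approach and ingredients}

If all ergodic measures are hyperbolic, then $f$ or $f^{-1}$ has a lamination as above (Theorem~\ref{t.E}). In the accessible case this is essentially contained in \cite{DYZ}. Our proof replaces periodic approximation by an elementary version of the flip-flop method of \cite{BBD}.

The central step is Proposition~\ref{p.growth}. Poincar\'e recurrence forces the stable set of the lamination to cross the center-unstable strip on each side of the lamination. Each crossing produces a new copy of a piece of the lamination. Counting these copies shows that the strip grows faster than the strong unstable disk bounding it. The idea of accumulating expanding points along a center curve also appears in the proof of \cite[Theorem~B]{DYZ}.

Such growth is impossible when the center is quasi-isometric. It is also impossible for collapsed Anosov flows, because on one side of the lamination the strip lies in a funnel of converging orbits. On tori it is possible. There we add a drift argument, modeled on the topological drift of \cite{ACW}.

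Section~\ref{s.statements} contains the statements. Section~\ref{s.measures} constructs nonhyperbolic measures, and Section~\ref{s.growth} proves the growth estimate. Sections~\ref{s.flows}, \ref{s.tori} and~\ref{s.three} prove Theorems~\ref{t.B}, \ref{t.C} and~\ref{t.A}, respectively.

\section{Statements of the main results}\label{s.statements}

\subsection{Preliminaries}

Let $M$ be a closed connected Riemannian manifold. We write $\PH^r(M)$ for the set of $C^r$-diffeomorphisms with an invariant dominated splitting
\[
TM=E^s\oplus E^c\oplus E^u,\qquad \dim E^c=1,
\]
where $E^s$ and $E^u$ are nontrivial and are uniformly contracted and expanded, respectively. The subset of those preserving a smooth volume $\Leb$ is $\PH^r_{\Leb}(M)$.

We put $E^{cs}=E^s\oplus E^c$ and $E^{cu}=E^c\oplus E^u$. The strong foliations are $\cF^s$ and $\cF^u$, and $\cF^*_r(x)$ is the open ball of radius $r$ in the leaf of $x$. \emph{Center arcs} and \emph{$cu$-disks} are arcs tangent to $E^c$ and disks tangent to $E^{cu}$. Let
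\[
\varphi=\log\|Df|_{E^c}\|,\qquad S_n\varphi=\sum_{i=0}^{n-1}\varphi\circ f^i,\qquad \lambda^c(\mu)=\int\varphi\,d\mu .
\]
An ergodic measure $\mu$ is \emph{nonhyperbolic} if $\lambda^c(\mu)=0$.

The map $f$ is \emph{dynamically coherent} if it preserves foliations $\cF^{cs}$ and $\cF^{cu}$ tangent to $E^{cs}$ and $E^{cu}$. They intersect in a center foliation $\cF^c$. We say that $f$ has \emph{quasi-isometric center} if it is dynamically coherent and there is $L>0$ with
\[
f^n(\cF^c_1(x))\subset\cF^c_L(f^n(x))\qquad\text{for all }x\in M,\ n\in\ZZ .
\]
We call $f\in\PH^1(\TT^d)$ \emph{derived from Anosov} if it is joined to a linear Anosov automorphism by a path in $\PH^1(\TT^d)$, or if $d=3$ and $f$ is homotopic to such an automorphism.

\begin{Remark}\label{r.covers}
If a lift of an iterate of $f$ to a finite cover is Anosov, or has a nonhyperbolic ergodic measure, then the same holds for $f$. We therefore pass freely to finite covers and iterates. In particular, we may assume that $E^c$ has an orientation preserved by $Df$.
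\end{Remark}

\subsection{Main results}

\begin{theoremalph}\label{t.A}
Let $M$ be a closed three-manifold and $f\in\PH^{1+\alpha}_{\Leb}(M)$. Then
\begin{itemize}
\item either $f$ is Anosov;
\item or $f$ has a nonhyperbolic ergodic measure.
\end{itemize}
\end{theoremalph}

When $\pi_1(M)$ is not virtually solvable, the proof uses the classification theorem of Fenley and Potrie \cite{FP}, which is a preprint. No other proof in this paper depends on it.

The next two theorems hold in every dimension.

\begin{theoremalph}\label{t.B}
Every $f\in\PH^{1+\alpha}_{\Leb}(M)$ with quasi-isometric center has a nonhyperbolic ergodic measure.
\end{theoremalph}

\begin{theoremalph}\label{t.C}
Let $f\in\PH^{1+\alpha}_{\Leb}(\TT^d)$ be derived from Anosov. Then
\begin{itemize}
\item either $f$ is Anosov;
\item or $f$ has a nonhyperbolic ergodic measure.
\end{itemize}
\end{theoremalph}

For $d=3$, Theorem~\ref{t.C} is \cite[Theorem~A]{DYZ}.

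Discretized Anosov flows have quasi-isometric center, and they include all $C^1$-small perturbations of time-one maps of Anosov flows \cite{Mar}. Maps with an invariant center foliation by circles of bounded length are dynamically coherent \cite{BB}, so they also have quasi-isometric center. Theorem~\ref{t.B} thus gives the following extension of \cite[Theorems~B and~C]{DYZ}.

\begin{Coro}
Let $f\in\PH^{1+\alpha}_{\Leb}(M)$. Suppose that $f$ is a discretized Anosov flow, or that it preserves a center foliation by circles of bounded length. Then $f$ has a nonhyperbolic ergodic measure.
\end{Coro}

\subsection{Two general criteria}

A \emph{$u$-lamination} is a nonempty compact invariant set saturated by $\cF^u$. It is \emph{minimal} if it contains no smaller $u$-lamination. In that case $\bigcup_{n\ge k}f^n(D)$ is dense in it, for each of its strong unstable disks $D$ and each $k$. A $u$-lamination is \emph{expanding} if $E^c$ is uniformly expanded on it.

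\begin{theoremalph}\label{t.E}
Suppose that $f\in\PH^{1+\alpha}_{\Leb}(M)$ has no nonhyperbolic ergodic measure. Then at least one of the following holds:
\begin{itemize}
\item every minimal $u$-lamination of $f$ is expanding;
\item $f^{-1}$ has an expanding $u$-lamination.
\end{itemize}
\end{theoremalph}

The second criterion involves the strong collapsed Anosov flows of \cite{BFP}, which we recall in Section~\ref{ss.caf}. They include the anomalous examples of \cite{BGHP}, by \cite[Theorem~A]{BFP}.

\begin{theoremalph}\label{t.F}
Let $f\in\PH^1_{\Leb}(M)$. Suppose that $f$ has quasi-isometric center, or that $\dim M=3$ and $f$ is a strong collapsed Anosov flow. Then neither $f$ nor $f^{-1}$ has an expanding $u$-lamination.
\end{theoremalph}

The following remains open.

\begin{Question}
Does the dichotomy hold for every $f\in\PH^{1+\alpha}_{\Leb}(M)$ when $\dim M\ge4$?
\end{Question}

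\section{Construction of nonhyperbolic measures: Proof of Theorem~\ref{t.E}}\label{s.measures}

In this section $f\in\PH^{1+\alpha}_{\Leb}(M)$.

\subsection{Orbits with bounded center derivative}

The function $\varphi$ is H\"older continuous. Hence for each $R>0$ there is $C(R)>0$ such that
\begin{equation}\label{e.dist}
|S_n\varphi(y)-S_n\varphi(y')|\le C(R)\qquad\text{whenever }f^n(y')\in\cF^u_R(f^n(y)).
\end{equation}

\begin{Lemma}\label{l.flip}
Let $Z$ be a $u$-lamination, $O$ a nonempty relatively open subset of $Z$, and $R>0$. Suppose that for every $x\in\overline O$ and each choice of sign there are $y\in\cF^u_R(x)$ and $n\ge1$ with
\begin{equation}\label{e.move}
f^n(y)\in O\qquad\text{and}\qquad \pm S_n\varphi(y)>C(R).
\end{equation}
Then $Z$ supports a nonhyperbolic ergodic measure.
\end{Lemma}

\begin{proof}
The hypothesis is open in $x$. By compactness we may always take $n\le n_*$ for a fixed $n_*$.

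Start with $x_0\in O$ and $t_0=0$. Given $x_j\in O$ and $t_j$, put $z_j=f^{-t_j}(x_j)$ and $T_j=S_{t_j}\varphi(z_j)$. Apply \eqref{e.move} at $x_j$, with the minus sign if $T_j\ge0$ and the plus sign otherwise. This gives $y_j$ and $n_j$. Set $x_{j+1}=f^{n_j}(y_j)$ and $t_{j+1}=t_j+n_j$.

Since $z_{j+1}=f^{-t_j}(y_j)$, inequality \eqref{e.dist} gives
\[
|T_{j+1}-T_j-S_{n_j}\varphi(y_j)|\le C(R).
\]
So $T_{j+1}-T_j$ has the chosen sign, and its modulus is at most $C_1=C(R)+n_*\|\varphi\|_\infty$. By induction, $|T_j|\le C_1$ for all $j$.

As $f^{-1}$ contracts $\cF^u$, the points $z_j$ converge to some $z\in Z$. Moreover $f^{t_j}(z)\in\cF^u_{R'}(x_j)$, with $R'$ independent of $j$. By \eqref{e.dist}, the sequence $S_{t_j}\varphi(z)$ is bounded. Hence so is $S_n\varphi(z)$. Every point of $\omega(z)$ then has bounded Birkhoff sums, and every ergodic measure on $\omega(z)$ is nonhyperbolic.
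\end{proof}

\subsection{The largest expanding lamination}

Let $\mathrm{Per}^-$ be the set of periodic points with negative center exponent. Define
\[
X=\{x\in M:\ \cF^u(x)\cap W^s(p)=\emptyset\text{ for every }p\in\mathrm{Per}^-\}.
\]
These stable manifolds are transverse to $\cF^u$. So $X$ is compact, invariant and $\cF^u$-saturated. For the same reason:
\begin{equation}\label{e.R}
\parbox{0.85\textwidth}{if $K$ is compact and disjoint from $X$, there is $R>0$ such that each disk $\cF^u_R(x)$, $x\in K$, meets $W^s(p)$ for some $p\in\mathrm{Per}^-$.}
\end{equation}
Clearly $X$ contains every expanding $u$-lamination.

\begin{Lemma}\label{l.X}
If $f$ has no nonhyperbolic ergodic measure, then $E^c$ is uniformly expanded on $X$.
\end{Lemma}

\begin{proof}
Let $\nu$ be ergodic with $\lambda^c(\nu)<0$. By Katok's closing lemma \cite{Kat}, there is $p\in\mathrm{Per}^-$ whose stable manifold meets $\cF^u(z)$ for a set of points $z$ of positive $\nu$-measure. So $\nu$ is not supported on $X$.

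Thus $\int\varphi\,d\nu>0$ for every invariant probability $\nu$ on $X$. By compactness of the space of measures, $S_n\varphi>0$ on $X$ for some $n$.
\end{proof}

\subsection{$u$-Gibbs states}

A \emph{$u$-Gibbs state} is an invariant probability with absolutely continuous conditional measures along $\cF^u$. We use the following facts from \cite[Section~11.2]{BDV}:
\begin{itemize}
\item the support of a $u$-Gibbs state is a $u$-lamination, and its ergodic components are $u$-Gibbs states;
\item for Lebesgue almost every $y$ in any strong unstable leaf, all limits of $\frac1n\sum_{i<n}\delta_{f^i(y)}$ are $u$-Gibbs states;
\item an invariant probability $\mu\ll\Leb$ is a $u$-Gibbs state for both $f$ and $f^{-1}$.
\end{itemize}
The next lemma is a variant of \cite[Proposition~4.1]{DYZ}.

\begin{Lemma}\label{l.minimal}
Suppose that $f$ has no nonhyperbolic ergodic measure. Let $\Lambda$ be a minimal $u$-lamination whose ergodic $u$-Gibbs states all have positive center exponent. Then $\Lambda$ is expanding.
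\end{Lemma}

\begin{proof}
Otherwise $\Lambda\not\subset X$ by Lemma~\ref{l.X}, and so $\Lambda\cap X=\emptyset$ by minimality. Take $R$ from \eqref{e.R} with $K=\Lambda$. Each disk $\cF^u_R(x)$, $x\in\Lambda$, contains a point where $S_n\varphi\to-\infty$. At almost every point of the same disk, $S_n\varphi\to+\infty$. Lemma~\ref{l.flip} with $Z=O=\Lambda$ gives a contradiction.
\end{proof}

\begin{Lemma}\label{l.open}
Let $\mu$ be an ergodic $u$-Gibbs state with $\lambda^c(\mu)<0$. Then $\mu\ll\Leb$. Moreover, there is a nonempty open set $V\subset\supp\mu$ in which $\Leb$-almost every point is generic for $\mu$.
\end{Lemma}

\begin{proof}
The Pesin unstable manifolds of $\mu$ are the leaves of $\cF^u$. So $\mu$ is a hyperbolic SRB measure, and its basin $B$ has positive volume \cite{PS}. The normalized restriction of $\Leb$ to $B$ is invariant, hence equal to $\mu$.

The rest is the argument of \cite[Theorem~1]{BDP}. Choose a Pesin stable disk in which almost every point, for the volume of the disk, is generic for $\mu$ under $f^{-1}$. Its local $\cF^u$-saturation contains an open set $V$. By absolute continuity of $\cF^u$, almost every point of $V$ is generic for $\mu$ under $f^{-1}$. Forward and backward averages agree $\Leb$-almost everywhere, so almost every point of $V$ lies in $B$.
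\end{proof}

\subsection{End of the proof of Theorem~\ref{t.E}}

If every ergodic $u$-Gibbs state has positive center exponent, then Lemma~\ref{l.minimal} gives the first alternative.

Otherwise there is one, $\mu$, with $\lambda^c(\mu)<0$. Since $\mu\ll\Leb$, its support is a $u$-lamination of $f^{-1}$. Suppose that this support carries an ergodic $u$-Gibbs state $\mu'$ of $f^{-1}$ with $\lambda^c(\mu')>0$, the exponent being computed for $f$. Lemma~\ref{l.open} for $f^{-1}$ gives an open set $V\subset\supp\mu'\subset\supp\mu$ in which almost every point is generic for $\mu'$. As $\mu(V)>0$ and $\mu\ll\Leb$, we get $\mu'=\mu$, which is absurd.

So Lemma~\ref{l.minimal} applies to $f^{-1}$ and to any of its minimal $u$-laminations inside $\supp\mu$. This gives the second alternative.\qed

\section{Growth beside an expanding lamination}\label{s.growth}

In this section $f\in\PH^1_{\Leb}(M)$ preserves an orientation of $E^c$, and $\Lambda$ is a minimal expanding $u$-lamination. Reversing the orientation exchanges the roles of the two sides defined below.

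\subsection{The local picture}

The set $\Lambda$ is hyperbolic. For $x\in\Lambda$, its unstable manifold $W^u(x)$ is tangent to $E^{cu}$ and saturated by $\cF^u$. We give it the induced Riemannian metric, which may be incomplete. We write $W^u_r(x)$ for the open ball of radius $r$ about $x$.

Choose a metric on $M$ in which the three bundles are almost orthogonal and $Df$ contracts $E^s$. We also require that $Df$ expand $E^{cu}$ by a factor at least $e^\chi>1$ on a neighborhood $U$ of $\Lambda$. Fix $\e_0$ so small that $U$ contains the $10\e_0$-neighborhood of $\Lambda$, and that the bundles are almost constant at that scale. For $x\in\Lambda$ we have the following.
\begin{itemize}
\item[(W1)] A center arc or $cu$-disk of size at most $\e_0$ which meets $W^u_{\e_0}(x)$ lies in $W^u(x)$. Indeed, its backward iterates stay in $U$ and shrink.
\item[(W2)] The plaque of $\cF^u$ through $x$ divides $W^u_{\e_0}(x)$ into a positive and a negative side, and $f^{-1}$ respects these sides. Hence $\cF^u(x)$ meets $W^u_{\e_0}(x)$ only in that plaque. It divides $W^u(x)$ into two connected sides $W^\pm(x)$, with $f(W^\pm(x))=W^\pm(f(x))$. We put $W^+_r(x)=W^+(x)\cap W^u_r(x)$.
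\item[(W3)] Let $r\le\e_0/10$. Any center curve leaving a point of $W^+_r(x)$ in the negative direction reaches $\cF^u_{2r}(x)$ within length $2r$. Until then it stays in $W^+(x)$.
\end{itemize}

Put $\e=\e_0/100$ and $\delta=\e/10$. A \emph{$\delta$-ball} is a compact ball of radius $\delta$ in some $W^u(x)$. Call a subset of a strong unstable leaf \emph{separated} if its points are at least $4\e$ apart in the leaf. By (W2), the disks $W^u_\e(z)$ centered at the points of a separated subset of $\Lambda$ are pairwise disjoint. For $x\in\Lambda$ define:
\begin{itemize}
\item $\beta_n(x)$, the largest cardinality of a separated subset of $f^n(\cF^u_\e(x))$;
\item $b_n=\max_{x\in\Lambda}\beta_n(x)$;
\item $N_n(x)$, the largest number of pairwise disjoint $\delta$-balls in $f^n(W^+_{2\e}(x))$.
\end{itemize}

Below, $C$ and $c$ denote positive constants independent of $x$, $k$ and $n$. A maximal separated set is $4\e$-dense, and a leaf ball of radius $4\e$ is covered by boundedly many leaf balls of radius $\e$. Therefore
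\begin{gather}
\beta_n(x)\le C\beta_k(x)\,b_{n-k}\qquad(0\le k\le n),\label{e.sub}\\
f^n(\cF^u_{4\e}(x))\text{ is covered by at most }Cb_n\text{ leaf balls of radius }4\e.\label{e.cover}
\end{gather}

\begin{Proposition}\label{p.growth}
For all large $n$ and all $x\in\Lambda$ we have $N_n(x)\ge c\,n\,\beta_n(x)$. In particular, $\max_{x}N_n(x)/b_n\to\infty$.
\end{Proposition}

\subsection{Returns to the stable set}

Write $\cF^s(\Lambda)=\bigcup_{x\in\Lambda}\cF^s(x)$. This set is invariant.

\begin{Lemma}\label{l.return}
For every $x\in\Lambda$, the half-disk $W^+_\e(x)$ meets $\cF^s(\Lambda)$.
\end{Lemma}

\begin{proof}
Let $r=\e/10$. Let $\Pi$ be the projection of the ball $B(x,2r)\subset M$ into $W^u_\e(x)$ along local strong stable leaves. Let $V^+$, $V^0$, $V^-$ be the preimages under $\Pi$ of $W^+(x)$, $\cF^u(x)$, $W^-(x)$. Then $V^0\subset\cF^s(\Lambda)$.

The bundles are almost constant. So there is an open neighborhood $B$ of $x$ such that every negative center arc of length $r$ starting in $B$ ends in $V^-$. If such an arc starts in $V^+$, it must meet $V^0$.

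By Poincar\'e recurrence, choose a forward recurrent point $y\in B\cap V^+$. Let $J$ be a negative center arc from $y$ to its first point $z\in V^0$. The forward orbit of $z$ stays $\e$-close to $\Lambda$. Center arcs of length at most $\e_0$ attached to this orbit are therefore expanded by $e^\chi$. Hence $f^n(J)$ has length at least $\e_0>r$ for all large $n$.

Take such an $n$ with $f^n(y)\in B\cap V^+$. The initial segment of $f^n(J)$ of length $r$ meets $V^0$ at a point $f^n(w)$, where $w\in J\setminus\{z\}\subset V^+$. Then $w\in\cF^s(\Lambda)$, and $\Pi(w)\in W^+_\e(x)\cap\cF^s(\Lambda)$.
\end{proof}

For $\eta>0$, let $Q_\eta(x)$ be the set of points of $W^+_\e(x)$ at distance greater than $\eta$ from $\cF^u(x)$ in $W^u(x)$.

\begin{Lemma}\label{l.copy}
There are $\eta>0$ and $n_0$ such that, for all $x\in\Lambda$ and $n\ge n_0$, the set $f^n(Q_\eta(x))$ contains at least $c\,b_n$ pairwise disjoint $\delta$-balls.
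\end{Lemma}

\begin{proof}
Let $\kappa=\delta/100$. By a \emph{copy of $x'\in\Lambda$} we mean a homeomorphic image of $\overline{W^u_{3\e}(x')}$ under a strong stable holonomy along paths of length less than $\kappa$. We first show:
\begin{quote}
for all $x,x'\in\Lambda$ there are $j\ge0$ and a compact set $\Delta\subset W^+_\e(x)$ such that $f^j(\Delta)$ contains a copy of $x'$.
\end{quote}
By Lemma~\ref{l.return}, $W^+_\e(x)$ meets $\cF^s(x_1)$ for some $x_1\in\Lambda$. A strong stable holonomy maps a compact neighborhood $\Delta_1$ of $x_1$ in $W^u(x_1)$ homeomorphically onto a set $\Delta\subset W^+_\e(x)$. Let $\sigma$ be a compact strong unstable disk through $x_1$ in the interior of $\Delta_1$.

For large $j$, the holonomy from $f^j(\Delta_1)$ to $f^j(\Delta)$ is along paths shorter than $\kappa/2$. Also $f^j(\Delta_1)\supset W^u_{\e_0}(f^j(y))$ for all $y\in\sigma$. By minimality we can choose such $j$ and $y$ with $f^j(y)$ as close to $x'$ as we wish. Then $\overline{W^u_{3\e}(x')}$ is mapped into $W^u_{\e_0}(f^j(y))$ by a holonomy along paths shorter than $\kappa/2$. Composing the two holonomies proves the assertion.

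Local unstable manifolds vary continuously and are transverse to $\cF^s$. So the assertion persists for nearby pairs $(x,x')$, with the same $j$ and a nearby $\Delta$. By compactness of $\Lambda\times\Lambda$, we may take $j\le n_0$ and $\Delta\subset Q_\eta(x)$, with $n_0$ and $\eta$ uniform.

Now let $n\ge n_0$, and choose $x'$ with $\beta_n(x')=b_n$. By \eqref{e.sub},
\[
\beta_{n-j}(x')\ge b_n/(Cb_j)\ge c\,b_n .
\]
Consider a separated subset of $f^{n-j}(\cF^u_\e(x'))$ of this cardinality. The closed balls of radius $2\delta$ about its points are pairwise disjoint and lie in $f^{n-j}(W^u_{2\e}(x'))$. A holonomy along paths shorter than $\kappa$ maps them to disjoint topological disks in $f^n(Q_\eta(x))$. The boundary of each such disk is at distance greater than $\delta$ from the image of the center. So each of them contains a $\delta$-ball.
\end{proof}

\subsection{Proof of Proposition~\ref{p.growth}}

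Choose $m$ with $\e e^{-\chi m}<\eta$. For each multiple $k$ of $m$ with $0\le k\le n-n_0$, take a separated set $Z_k\subset f^k(\cF^u_\e(x))$ with $\beta_k(x)$ points. The sets
\begin{equation}\label{e.sets}
f^{-k}(Q_\eta(z)),\qquad z\in Z_k,
\end{equation}
lie in $W^+_{2\e}(x)$.

They are pairwise disjoint. For a fixed $k$ this holds because $Z_k$ is separated. If $k<k'$ and $z'\in Z_{k'}$, then $f^{k-k'}(Q_\eta(z'))$ lies within distance $\e e^{-\chi m}<\eta$ of $\cF^u(f^k(x))$. So it misses $Q_\eta(z)$ for every $z\in Z_k$.

By Lemma~\ref{l.copy}, the $f^n$-image of each set in \eqref{e.sets} contains $c\,b_{n-k}$ disjoint $\delta$-balls. Using \eqref{e.sub}, we get
\[
N_n(x)\ \ge\ c\sum_k\beta_k(x)\,b_{n-k}\ \ge\ \frac cC\cdot\frac{n-n_0}{m}\cdot\beta_n(x).
\]
This proves the proposition.\qed

\section{Quasi-isometric centers and collapsed Anosov flows: Proofs of Theorems~\ref{t.F} and~\ref{t.B}}\label{s.flows}

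The hypotheses of Theorem~\ref{t.F} are symmetric in $f$ and $f^{-1}$. An expanding $u$-lamination lifts to finite covers, and it contains a minimal one for any iterate. It is therefore enough to exclude a lamination $\Lambda$ as in Section~\ref{s.growth}.

\subsection{The coherent case}

\begin{Lemma}\label{l.long}
In the setting of Section~\ref{s.growth}, suppose that $f$ is dynamically coherent. Then for every $L>0$ there is $x\in\Lambda$ such that $W^u(x)$ contains the positive arc of $\cF^c(x)$ of length $L$ starting at $x$. The same holds for negative arcs.
\end{Lemma}

\begin{proof}
Suppose that this fails for some $L$. By (W3), each point of $f^n(W^+_{2\e}(x))$ is joined to $f^n(\cF^u_{4\e}(x))$ by an arc of $\cF^c$ inside $W^u(f^n(x))$. This arc has length less than $L$.

By \eqref{e.cover}, $f^n(W^+_{2\e}(x))$ is then covered by $Cb_n$ balls of radius $L+4\e$ in the leaf $\cF^{cu}(f^n(x))$. Such balls have uniformly bounded volume. Hence $N_n(x)\le Cb_n$, contradicting Proposition~\ref{p.growth}.
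\end{proof}

The arcs given by Lemma~\ref{l.long} shrink under backward iteration. So we obtain:
\begin{equation}\label{e.unbounded}
\parbox{0.85\textwidth}{if $f\in\PH^1_{\Leb}(M)$ is dynamically coherent and has an expanding $u$-lamination, then the forward iterates of arcs of $\cF^c$ of length at most $1$ do not have uniformly bounded length.}
\end{equation}
This proves Theorem~\ref{t.F} for quasi-isometric centers. Together with Theorem~\ref{t.E}, it proves Theorem~\ref{t.B}.

\subsection{Collapsed Anosov flows}\label{ss.caf}

A \emph{strong collapsed Anosov flow} $f$ comes with a topological Anosov flow on $M$ and a continuous map $h$ homotopic to the identity \cite[Section~2]{BFP}. The map $h$ semiconjugates a self orbit equivalence of the flow to $f$. It sends orbits to center curves, and weak leaves to surfaces tangent to $E^{cs}$ and $E^{cu}$.

When $f$ preserves volume, the flow is transitive \cite[Remark~4.9]{BFP}. It is then orbit equivalent to a smooth Anosov flow $\phi$ on a closed three-manifold $M'$ \cite{Sha}. Compose $h$ with this equivalence, and lift to the universal covers. We obtain a map $h\colon\widetilde M'\to\widetilde M$ with the following properties, which are all that we use.
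\begin{itemize}
\item[(H1)] $h$ is onto and uniformly continuous, and preimages of unit balls have uniformly bounded diameter.
\item[(H2)] $h$ maps each orbit of $\phi$ monotonically onto a complete center curve. The directions of these curves define an orientation of $E^c$.
\item[(H3)] $h$ maps each weak unstable leaf of $\phi$ onto a properly embedded $C^1$ plane tangent to $E^{cu}$. The same holds for weak stable leaves and $E^{cs}$.
\end{itemize}
For $f^{-1}$ one uses the reversed flow.

\subsection{End of the proof of Theorem~\ref{t.F}}

Orient $E^c$ so that forward orbits of $\phi$ are mapped to \emph{negative} center rays. We work in the universal covers. Fix $x\in\Lambda$ and $n\ge0$. Choose a weak unstable leaf $\mathcal L$ of $\phi$ with $f^n(x)\in h(\mathcal L)$.

For each $k\ge0$, the complete surface $f^{-k}(h(\mathcal L))$ is tangent to $E^{cu}$. By (W1), it contains $W^u_{\e_0}(f^{n-k}(x))$. Hence $W^u(f^n(x))$ is an open subset of the plane $h(\mathcal L)$.

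Take $N_n(x)$ disjoint $\delta$-balls $B_i\subset f^n(W^+_{2\e}(x))$. Choose $z_i\in\mathcal L$ mapped to the center of $B_i$. Let $B_i'$ be the ball of radius $\delta'$ about $z_i$ in $\mathcal L$. Here $\delta'$ is a uniform constant, chosen by (H1) so that $h(B_i')$ has diameter less than $\delta/2$. The connected set $h(B_i')\subset h(\mathcal L)$ cannot reach $\partial B_i$, so it lies in $B_i$. In particular, the balls $B_i'$ are pairwise disjoint.

Put
\[
E=\mathcal L\cap h^{-1}\big(f^n(\cF^u_{4\e}(x))\big).
\]
The forward orbit of a point of $B_i'$ is mapped by $f^{-n}\circ h$ to a negative center ray starting in $W^+_{2\e}(x)$. By (W3), this orbit meets $E$. Thus
\[
\bigcup_iB_i'\ \subset\ \bigcup_{k\ge0}\phi_{-k}(E_1),\qquad\text{where }E_1=\bigcup_{0\le t\le1}\phi_{-t}(E).
\]

By \eqref{e.cover} and (H1), $E_1$ is covered by $Cb_n$ balls of $\widetilde M'$ of uniformly bounded radius. The lifted weak unstable foliation has no closed transversal, by Novikov's theorem. So $\mathcal L$ meets each foliation box in at most one plaque. It follows that $E_1$ has area at most $Cb_n$ in $\mathcal L$.

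The maps $\phi_{-k}$ contract area on weak unstable leaves exponentially. So $\bigcup_iB_i'$ also has area at most $Cb_n$. Each $B_i'$ has area at least $c$, and therefore $N_n(x)\le Cb_n$. This contradicts Proposition~\ref{p.growth}.\qed

\section{Derived from Anosov diffeomorphisms: Proof of Theorem~\ref{t.C}}\label{s.tori}

\subsection{The semiconjugacy}

We use the same notation for objects on $\TT^d$ and for their lifts to $\RR^d$.

\begin{Theorem}[\cite{FPS}; for $d=3$, \cite{Pot,HP1,Ure}]\label{t.semi}
Let $f$ be derived from Anosov, with linear part $A$. Then $f$ is dynamically coherent, and $A$ has a dominated splitting $E^s_A\oplus E^c_A\oplus E^u_A$ with the same dimensions as that of $f$. There is a continuous surjection $h\colon\RR^d\to\RR^d$, commuting with integer translations and satisfying $h\circ f=A\circ h$, such that:
\begin{enumerate}
\item for $*=cs,cu,c$, the leaves of $\cF^*$ are the preimages of the translates of $E^*_A$;
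\item the fibers of $h$ are points or center arcs, of uniformly bounded length;
\item in $\RR^d$, each leaf of $\cF^u$ meets each leaf of $\cF^{cs}$ exactly once, and likewise for $\cF^s$ and $\cF^{cu}$.
\end{enumerate}
\end{Theorem}

From now on, suppose that $f\in\PH^{1+\alpha}_{\Leb}(\TT^d)$ is derived from Anosov, is not Anosov, and has no nonhyperbolic ergodic measure. We seek a contradiction.

Replacing $f$ by $f^{2}$ or $f^{-2}$, we assume that the center eigenvalue $\lambda$ of $A$ satisfies $\lambda>1$. Write $h=(h^s,h^c,h^u)$, with $h^c$ real-valued. Orient $E^c$ so that $h^c$ is nondecreasing on center leaves. Both $h^c$ and $h^u$ are constant on strong stable leaves.

By item~2 and compactness, center arcs on which $h^c$ has bounded oscillation have bounded length. So backward iterates of unit center arcs have uniformly bounded length. By \eqref{e.unbounded}, $f^{-1}$ has no expanding $u$-lamination. Theorem~\ref{t.E} then gives:
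\begin{equation}\label{e.all}
\text{every minimal $u$-lamination of $f$ is expanding.}
\end{equation}
Fix one of them, $\Lambda$. It lies in the set $X$ of Section~\ref{s.measures}.

By Lemma~\ref{l.X}, $X$ is hyperbolic, and so $X\ne\TT^d$. A proper compact invariant hyperbolic set of a conservative $C^{1+\alpha}$-diffeomorphism has zero volume \cite{BV}. Consequently
\begin{equation}\label{e.nodisk}
X\text{ contains no }cu\text{-disk.}
\end{equation}
Indeed, such a disk would yield an open set of points converging to $X$, and almost all of these points would lie in $X$ by recurrence. We choose the metric so that $\varphi>0$ on a compact neighborhood $U$ of $X$.

For $x,y\in\RR^d$, consider the center leaf $\cF^{cu}(x)\cap\cF^{cs}(y)$. It contains exactly one point $[x,y]$ of $\cF^u(x)$ and exactly one point of $\cF^s(y)$. Let $\tau_x(y)$ be the signed length of the center arc from the first point to the second. This is continuous in $(x,y)$, and it depends on $x$ only through $\cF^u(x)$.

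On each strong unstable leaf $\sigma\subset\RR^d$, the map $h^u$ is a homeomorphism onto $E^u_A$. Put $g_\sigma=h^c\circ(h^u|_\sigma)^{-1}$. Call $\sigma$ \emph{flat} if $g_\sigma$ is constant. Since $h^c$ is monotone on center leaves,
\begin{equation}\label{e.sign}
\text{if }h^c(y)-g_{\cF^u(x)}(h^u(y))\ne0,\text{ then }\tau_x(y)\text{ has the same sign.}
\end{equation}

\subsection{A drift argument}

We first recall the nonstationary linearization of the center along $\Lambda$ (compare \cite{KL}). For $x\in\Lambda$ and $y\in\cF^c(x)$ near $x$, put
\[
\psi_x(y)=\int_x^y\exp\sum_{k\ge1}\big(\varphi(f^{-k}(x))-\varphi(f^{-k}(z))\big)\,dz ,
\]
where the integral is with respect to signed arc length. Then $\psi_{f(x)}\circ f=e^{\varphi(x)}\psi_x$. So the inverses of the maps $\psi_x$ extend to injective maps $H_x\colon\RR\to\cF^c(x)$, continuous in $(x,t)$, with
\begin{equation}\label{e.lin}
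f(H_x(t))=H_{f(x)}(e^{\varphi(x)}t).
\end{equation}
The signed length from $x$ to $H_x(t)$ is $t+o(t)$ as $t\to0$, uniformly in $x$.

For $x'\in\cF^u(x)$, let $\rho(x,x')=\exp\sum_{k\ge1}\big(\varphi(f^{-k}(x'))-\varphi(f^{-k}(x))\big)$. Then
\begin{equation}\label{e.hol}
H_{x'}(\rho(x,x')t)\in\cF^u(H_x(t)).
\end{equation}
To see this, let $t\ne0$ and $t_n=e^{-S_n\varphi(f^{-n}(x))}t$. For large $n$, the local strong unstable leaf of $H_{f^{-n}(x)}(t_n)$ contains a point $H_{f^{-n}(x')}(t_n')$. By domination, $d(f^{-n}(x),f^{-n}(x'))=o(|t_n|)$. Continuity of the bundles then gives $t_n'/t_n\to1$. The number $e^{S_n\varphi(f^{-n}(x'))}t_n'$ is independent of $n$, so it equals its limit $\rho(x,x')t$.

The next lemma adapts the topological drift of \cite{ACW}. The difference is that the crossing path need not lie in $\Lambda$.

\begin{Lemma}\label{l.drift}
Let $\gamma\colon[0,1]\to\RR^d$ be a path whose forward iterates converge uniformly to $X$. Then there is no $x\in\Lambda$ with
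\begin{equation}\label{e.cross}
\tau_x(\gamma(0))<0<\tau_x(\gamma(1)).
\end{equation}
\end{Lemma}

\begin{proof}
Suppose that there is such a point. Let $O$ be the set of points of $\Lambda\subset\TT^d$ having a lift that satisfies \eqref{e.cross}. It is nonempty, relatively open and $\cF^u$-saturated. By minimality every orbit in $\Lambda$ meets $O$, and hence so does every $\alpha$-limit set.

For $x\in\Lambda$, let $T_x=\{t:H_x(t)\in X\}$. By \eqref{e.lin} and \eqref{e.hol},
\[
T_{f(x)}=e^{\varphi(x)}T_x,\qquad T_{x'}=\rho(x,x')T_x\quad\text{for }x'\in\cF^u(x).
\]
Call a finite set $F\subset\RR$ \emph{realized} if $aF\subset T_x$ for some $x\in\Lambda$ and $a>0$. The set $\{0\}$ is realized. We show that if $F$ is realized and $t\in\RR$, then $F\cup\{t\}$ is realized.

Iterating backward, we find numbers $a_i\to0$ and points $x_i\in\Lambda$ with $a_iF\subset T_{x_i}$. We can arrange that the $x_i$ converge in $\RR^d$ to a point satisfying \eqref{e.cross}. For $s\in[0,1]$ put
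\[
x_i(s)=[x_i,\gamma(s)],\qquad a_i(s)=\rho(x_i,x_i(s))\,a_i .
\]
Then $a_i(s)F\subset T_{x_i(s)}$. The leaf distance from $x_i$ to $x_i(s)$ is bounded, so $a_i(s)\to0$ uniformly in $s$.

The signed length from $x_i(s)$ to $H_{x_i(s)}(a_i(s)t)$ is continuous in $s$ and tends to zero uniformly. On the other hand, $\tau_{x_i}(\gamma(s))$ passes from a negative to a positive value, both bounded away from zero. So for large $i$ these two functions agree at some $s_i$. This means that
\[
H_{x_i(s_i)}(a_i(s_i)t)\in\cF^s(\gamma(s_i)),
\]
and the stable distance between these two points is bounded.

Choose $m_i\to\infty$ such that $a_i'=a_i(s_i)e^{S_{m_i}\varphi(x_i(s_i))}$ lies in $[1,e^{\|\varphi\|_\infty}]$. Along a subsequence, $a_i'\to a'$ and $f^{m_i}(x_i(s_i))\to x'$ in $\TT^d$. Then $a'F\subset T_{x'}$, and
\[
H_{x'}(a't)=\lim_i f^{m_i}(\gamma(s_i))\in X .
\]
So $F\cup\{t\}$ is realized.

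By induction, $\{0,\frac1k,\frac2k,\dots,1\}$ is realized for every $k$. After iterating, we may take its scale $a$ in $[1,e^{\|\varphi\|_\infty}]$. Letting $k\to\infty$, we obtain $x\in\Lambda$ with $[0,1]\subset T_x$. Thus $X$ contains a center arc together with its $\cF^u$-saturation. This contradicts \eqref{e.nodisk}.
\end{proof}

\subsection{End of the proof of Theorem~\ref{t.C}}

\emph{Step 1: a disk on which expansion is trapped near $X$.}
Let $O=\TT^d\setminus U$. As $X\ne\TT^d$, the set $\mathrm{Per}^-$ is nonempty. Since $\varphi>0$ on $U$, every orbit in $\mathrm{Per}^-$ meets $O$. Take $R$ from \eqref{e.R} with $K=\overline O$. Then \eqref{e.move} holds with the minus sign at every point of $\overline O$.

By Lemma~\ref{l.flip}, it fails with the plus sign at some $x_0\in\overline O$. Let $D=\cF^u_R(x_0)$. This disk meets $W^s(p)$ for some $p\in\mathrm{Per}^-$. Consider the relatively open sets
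\[
G_n=\{y\in D:S_n\varphi(y)>C(R)\},\qquad G=\bigcup_{n\ge1}G_n .
\]
If $y\in G_n$, then $f^n(y)\in U$, and so $y\in G_{n+1}$. Thus $f^k(G_n)\subset U$ for all $k\ge n$. Note that $G$ contains $D\cap\cF^s(\Lambda)$.

The forward iterates of any compact set $K\subset G$ converge uniformly to $X$. Indeed, $K\subset G_n$ for some $n$. Suppose that $f^{k_i}(y_i)\to z$ with $y_i\in K$ and $k_i\to\infty$. The sets $f^{k_i}(G_n)$ contain arbitrarily large leaf balls about $f^{k_i}(y_i)$. So all iterates of $\cF^u(z)$ lie in $U$. This leaf therefore misses the stable manifolds of $\mathrm{Per}^-$, and $z\in X$.

\smallskip
\emph{Step 2: $h^c$ is constant on $D$.}
Lift $D$ to $\RR^d$. We claim that for every $x\in\Lambda$ the function $\tau_x$ does not take both signs on $D$.

Otherwise take a path in $D$ from a point where $\tau_x<0$ to a point where $\tau_x>0$. Let $b$ be the infimum of the times at which $\tau_x>0$. Let $a$ be the supremum of the times before $b$ at which $\tau_x<0$. Then $\tau_x=0$ on $[a,b]$, so this part of the path lies in $\cF^s(\Lambda)$, hence in $G$. Enlarging $[a,b]$ slightly gives a path in $G$ that satisfies \eqref{e.cross}. This contradicts Lemma~\ref{l.drift}.

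Let $g=g_{\cF^u(x_0)}$ and $\Omega=h^u(D)$. Let $\sigma\subset\RR^d$ be any leaf of $\Lambda$. Apply the claim and \eqref{e.sign} to the leaves $\sigma+k$, $k\in\ZZ^d$. We find that
\[
v\longmapsto g(v)-g_\sigma(v-k^u)-k^c
\]
does not take both signs on $\Omega$. Here $k^c$ and $k^u$ are the components of $k$ along $E^c_A$ and $E^u_A$.

The pairs $(k^c,k^u)$ are dense in $\RR\times E^u_A$, because the stable foliation of $A$ is minimal. Hence, for every $w\in E^u_A$, the function $g(v)-g_\sigma(v-w)$ is constant on the open set $\Omega$. So the small increments of $g_\sigma$ are translation invariant, and $g_\sigma$ is affine. Its linear part $\ell$ is also the linear part of $g|_\Omega$, and so does not depend on $\sigma$.

The identity $g_{f(\sigma)}(Av)=\lambda g_\sigma(v)$ now gives $\ell\circ A=\lambda\ell$. Since $\lambda$ is not an eigenvalue of $A|_{E^u_A}$, we get $\ell=0$. So $h^c$ is constant on $D$.

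\smallskip
\emph{Step 3: conclusion.}
The iterates of $D$ contain arbitrarily large leaf balls centered at points converging to $p$. By Step~2, $\cF^u(p)$ is flat. Hence all leaves of the $u$-lamination $\Gamma=\overline{\bigcup_j\cF^u(f^j(p))}$ are flat. The map $h$ sends each of them onto a translate of $E^u_A$.

Let $T$ be the closure of $E^u_A$ in $\TT^d$. Then $h(\Gamma)$ is the union of the finitely many cosets $A^j(h(p))+T$. Let $\Lambda'\subset\Gamma$ be a minimal $u$-lamination. It is expanding by \eqref{e.all}. The compact invariant set $h(\Lambda')$ contains one of these cosets, hence all of them. So in $\RR^d$ there is $q\in\Lambda'$ with $h(q)=h(p)$.

The points $q$ and $p$ are distinct and lie on the same center leaf. Say that $p$ is on the positive side of $q$; the other case is symmetric. The leaves $\cF^u(q)$ and $\cF^u(p)$ bound a band in $\cF^{cu}(q)$. The function $h^c$ takes the same constant value on both leaves. By monotonicity, it is constant on the band.

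The connected set $W^+(q)$ misses $\cF^u(q)$. It also misses $\cF^u(p)$, because $p\notin\Lambda'$. So it lies in the band. Thus $h^c$ is constant on $W^+(x)$ for every $x$ in the iterates of $\cF^u(q)$, and these are dense in $\Lambda'$. By continuity of local unstable manifolds and by invariance, $h^c$ is constant on $W^+(x)$ for every $x\in\Lambda'$.

Every arc of $\cF^c$ in $W^+(x)$ therefore lies in a fiber of $h$, and these fibers have uniformly bounded length. This contradicts Lemma~\ref{l.long} for $\Lambda'$.\qed

\section{Dimension three: Proof of Theorem~\ref{t.A}}\label{s.three}

We use two classification theorems.

\begin{Theorem}[Hammerlindl--Potrie \cite{HP1,HP2}]\label{t.HP}
Let $M$ be a closed three-manifold with virtually solvable fundamental group. Let $f\in\PH^1(M)$ have no wandering points. Then some lift of an iterate of $f$ to a finite cover is one of the following:
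\begin{itemize}
\item a diffeomorphism of $\TT^3$ homotopic to Anosov;
\item a dynamically coherent map whose center foliation is a circle bundle;
\item a discretized suspension Anosov flow.
\end{itemize}
\end{Theorem}

\begin{Theorem}[Fenley--Potrie \cite{FP}]\label{t.FP}
Let $M$ be a closed three-manifold whose fundamental group has exponential growth. Let $f\in\PH^1(M)$ be chain transitive, and suppose that $Df$ preserves orientations of $E^s$, $E^c$ and $E^u$. Then $f$ is a strong collapsed Anosov flow.
\end{Theorem}

This is Theorem~A of \cite{FP} in its strong form. There the center leaves are shown to be quasigeodesics in the leaves of the branching foliations. Under our orientability assumption, that property is equivalent to being a strong collapsed Anosov flow \cite{BFP}.

\begin{proof}[Proof of Theorem~\ref{t.A}]
Since $f$ preserves volume and $M$ is connected, $f$ has no wandering points and is chain transitive. The same holds for lifts of its iterates to connected finite covers, to which we may pass by Remark~\ref{r.covers}.

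Suppose first that $\pi_1(M)$ is virtually solvable. In the first case of Theorem~\ref{t.HP}, we apply Theorem~\ref{t.C}. In the other two cases the center is quasi-isometric, and we apply Theorem~\ref{t.B}.

Otherwise $\pi_1(M)$ has exponential growth, by the Tits alternative for three-manifold groups. After passing to a finite cover and an iterate, Theorem~\ref{t.FP} shows that $f$ is a strong collapsed Anosov flow. By Theorem~\ref{t.F}, neither $f$ nor $f^{-1}$ has an expanding $u$-lamination. By Theorem~\ref{t.E}, $f$ has a nonhyperbolic ergodic measure.
\end{proof}

\end{document}
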